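\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\DISC}{\mathrm{DISC}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bo}{\boldsymbol{\omega}}
\newcommand{\bt}{\boldsymbol{\tau}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
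\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Spencer's Theorem and the Koml\'os Problem:\\ Nonlinear Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A map $F:\{-1,1\}^n\to\R^d$ is \emph{odd} if $F(-x)=-F(x)$, and its \emph{discrepancy} is $\DISC(F):=\min_x\|F(x)\|_\infty$. For linear $F$ this is the discrepancy of a matrix. We prove that $\DISC(F)=O(\sqrt d)$ whenever $F$ is odd and reversing a single sign changes each coordinate of $F$ by at most one. Thus Spencer's ``six standard deviations'' theorem holds, with a larger constant, without linearity. The bound is best possible up to that constant and requires no relation between $n$ and $d$. It removes the logarithm from the $O(\sqrt{d\log d})$ bound on non-additive discrepancy due to Hollender, Manurangsi, Meka, and Suksompong and to Dupr\'e la Tour and Fujii. Under the normalisation of Koml\'os, where reversing a sign moves $F$ by at most one in Euclidean norm, we prove that $\DISC(F)=O(\log^{7/2}d)$. Both proofs rest on a form of error reduction by independent repetition, carried out on mod $2$ chains.
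\end{abstract}

\section{Introduction}

For a matrix $M\in\R^{d\times n}$, write $\DISC(M):=\min_{x\in\{-1,1\}^n}\|Mx\|_\infty$ for its \emph{discrepancy}. If all entries of $M$ lie in $[-1,1]$, then linear algebra followed by random rounding gives $\DISC(M)=O(\sqrt{d\log d})$. Spencer's theorem~\cite{Spencer} improves this to $O(\sqrt d)$, which Hadamard matrices show to be the correct order.

Koml\'os conjectured that $\DISC(M)=O(1)$ if the columns of $M$ have Euclidean norm at most one. This contains Spencer's theorem as well as the conjecture of Beck and Fiala~\cite{BF}, that a hypergraph of maximum degree $t$ has discrepancy $O(\sqrt t)$. Banaszczyk's bound $O(\sqrt{\log n})$~\cite{Ban} stood until the work of Bansal and Jiang~\cite{BJ}. In the meantime the conjecture was verified for randomly perturbed matrices with $n=\omega(d\log d)$ columns, by Bansal, Jiang, Meka, Singla, and Sinha~\cite{BJMSS} for Gaussian noise, and by Aigner-Horev, Hefetz, and Trushkin~\cite{AHT} for Rademacher noise. Guo, Fang, and Lu~\cite{GFL} have now proved it in full; see also~\cite{KL}.

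In all of these results, perturbed or not, the effect of one sign does not depend on the other signs. Many balancing problems lack this feature. The value of a bundle of goods need not be the sum of the values of its members, and the same goes for the rank, the coverage, or the chromatic number of a set. It is natural to ask whether the basic bounds of discrepancy theory need linearity at all, or only that each sign has a small influence.

Call $F:\{-1,1\}^n\to\R^d$ \emph{odd} if $F(-x)=-F(x)$ for every $x$, and set
\[
\DISC(F):=\min_{x\in\{-1,1\}^n}\|F(x)\|_\infty .
\]
An odd map is a \emph{Spencer map} if $\|F(x)-F(x')\|_\infty\le1$ whenever $x$ and $x'$ differ in exactly one coordinate. It is a \emph{Koml\'os map} if $\|F(x)-F(x')\|_2\le1$ for all such pairs. The classical settings correspond to $F(x)=Mx/2$.

The results closest to ours are those of Hollender, Manurangsi, Meka, and Suksompong~\cite{HMMS} and of Dupr\'e la Tour and Fujii~\cite{DF}, who were motivated by fair division. In the present language, they proved that every Spencer map has discrepancy $O(\sqrt{d\log d})$. Here the Borsuk--Ulam theorem replaces linear algebra, and the logarithm again comes from random rounding. Spencer's method does not readily remove it: the difference of two signings with similar images has no meaning for a nonlinear map, and fixing some of the signs destroys oddness.

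\subsection{Our contribution}

Our main result is the nonlinear form of Spencer's theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all positive integers $n$ and $d$, every Spencer map $F:\{-1,1\}^n\to\R^d$ satisfies $\DISC(F)\le C\sqrt d$.
\end{theorem}

The same argument gives the nonlinear Koml\'os bound up to a polylogarithmic factor. We know of no earlier bound for such maps that is subpolynomial in $d$.

\begin{theorem}\label{thm:komlos}
There is an absolute constant $C$ such that, for all positive integers $n$ and $d$, every Koml\'os map $F:\{-1,1\}^n\to\R^d$ satisfies $\DISC(F)\le C\log^{7/2}(2d)$.
\end{theorem}

Given set functions $f_1,\dots,f_d$, put $F_i(x):=\frac12\big(f_i(S)-f_i([n]\setminus S)\big)$, where $S=\{j:x_j=1\}$. Applying the theorems to $F$ and to $F/\sqrt t$ yields non-additive versions of the Spencer and Beck--Fiala bounds.

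\begin{corollary}
Let $f_1,\dots,f_d:2^{[n]}\to\R$ each change by at most one when an element is added to a set. Then some $S\subseteq[n]$ satisfies $|f_i(S)-f_i([n]\setminus S)|=O(\sqrt d)$ for every $i\in[d]$. If every element influences at most $t$ of the functions, then some $S$ attains the bound $O\big(\sqrt t\log^{7/2}(2d)\big)$.
\end{corollary}

Theorem~\ref{thm:main} is also a sharp Borsuk-type theorem for the discrete cube. The upper bound below is the Hadamard colouring used by Balogh, Cherkashin, and Kiselev~\cite{BCK} for generalised Kneser graphs.

\begin{corollary}
For $1\le t\le\sqrt n/2$, the graph on $\{-1,1\}^n$ in which two vectors are adjacent if they agree in at most $t$ coordinates has chromatic number $\Theta(t^2)$.
\end{corollary}

\begin{proof}
Given the colour classes $A_1,\dots,A_d$ of a proper colouring, use the Hamming distance to define $F_i(x):=\frac12(\dist(-x,A_i)-\dist(x,A_i))$. This is a Spencer map and $F_i>t/2$ on $A_i$, so $C\sqrt d>t/2$. Conversely, take a Hadamard matrix of order $m\in(t^2,2t^2]$. Colour $x$ by a signed row whose inner product with $(x_1,\dots,x_m)$ is at least $\sqrt m$. Two vectors of the same colour agree in at least $\sqrt m>t$ coordinates.
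\end{proof}

\begin{remark}{\bf Optimality.}
Theorem~\ref{thm:main} is tight, up to the value of $C$, already for linear maps with $n\ge d$. Our constant is very large and the proof gives no efficient algorithm. Theorem~\ref{thm:komlos} falls short of the constant bound known for matrices; see Question~\ref{que}.
\end{remark}

\begin{remark}{\bf Oddness.}
Oddness cannot be weakened to the requirement that $F$ have mean zero. If $s(x)=\frac12\sum_jx_j$, then the map $(s,\,|s|-\Ex|s|)$ has $d=2$ and discrepancy $\Omega(\sqrt n)$.
\end{remark}

\subsection{Our approach}

To apply the Borsuk--Ulam theorem one extends $F$ to the faces of the solid cube, and needs the extension to stay close to the values that $F$ actually takes. The extensions we use, called \emph{fillings}, are random and multi-valued: each face is sent to a random polyhedral chain mod $2$. We allow a filling to have a bad part, far from all values of $F$, and we keep track of its expected volume.

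The main step improves a filling by \emph{consensus}. We run $q$ independent copies of it, divide the free coordinates of a face among them, force their outputs to nearly agree by means of a Borsuk--Ulam theorem for the group $\Z_2^a$ of order $q$, and return the mean. The mean is bad only if all $q$ outputs are, so the normalised bad volume is essentially raised to the power $q$. For Spencer maps, the tolerances in successive rounds form a geometric series with sum $O(\sqrt d)$, and the bad volume ends up exponentially small in $d$.

If $F$ had no small value, then a random shift of this filling would cover the origin with probability less than $e^{-14d}$ on every face. A union bound over the faces is too costly when $n$ is large. Instead, further rounds of consensus, with negligible tolerance, drive this probability to zero, which contradicts the Borsuk--Ulam theorem.

The consensus step is modelled on Steenrod's construction of cohomology operations~\cite{Steenrod}. Iterated antipodal symmetries and random cones appear in Gromov's work on waists and overlaps~\cite{Gromov03,Gromov10}, and repeated squaring of a failure probability underlies the iterated Radon points of~\cite{CEMST}. Exponentially distributed thresholds are borrowed from low-diameter decompositions; see, e.g.,~\cite{MPX}.

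\section{Preliminaries}

We first collect the topological tools and then three volume estimates. Logarithms are natural, and $\mathbb N=\{0,1,2,\dots\}$.

\subsection{Key tools}

All chain complexes are over $\mathbb F_2$ and live in non-negative degrees. Each carries an \emph{augmentation} $\eps$, a non-zero linear functional that vanishes on boundaries and in positive degrees. Unless stated otherwise, $\eps$ counts points mod $2$. A \emph{morphism} is a linear map that preserves degrees and commutes with $\partial$ and $\eps$. Groups act diagonally on tensor products.

A complex is \emph{acyclic} if every cycle in $\ker\eps$ is a boundary. Equivalently, for each $o$ of degree $0$ with $\eps(o)=1$ there is a \emph{contraction} to $o$: a linear map $h$ raising degrees by one, with $\partial h+h\partial=1+P$, where $P(u):=\eps(u)o$. Contractions $h_b$ of finitely many complexes yield the contraction
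\begin{equation}\label{eq:contraction}
\sum_b P_1\otimes\cdots\otimes P_{b-1}\otimes h_b\otimes1\otimes\cdots\otimes1
\end{equation}
of their tensor product. We use four standard acyclic complexes.

\medskip\noindent{\bf Cubes.}
Let $\sI$ be the complex of $[-1,1]$, with two vertices and one edge. The faces of $[-1,1]^n$ form a basis of $\sI^n:=\sI^{\otimes n}$. Each coordinate of a face is either \emph{free} or \emph{fixed} at $\pm1$.

\medskip\noindent{\bf Simplices.}
For a set $\Omega$, the complex $\sS(\Omega)$ has the \emph{$j$-simplices} $(\omega_0,\dots,\omega_j)\in\Omega^{j+1}$ as a basis in degree $j$, and $\partial$ sums over the deletions of one vertex. Prepending a vertex is a contraction. If $\Omega$ is a probability space, then a \emph{random $j$-simplex} is one whose vertices are independent samples from $\Omega$. The Alexander--Whitney morphism
\[
\sS(\Omega_1\times\dots\times\Omega_m)\to\sS(\Omega_1)\otimes\dots\otimes\sS(\Omega_m)
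\]
sends $(\omega_0,\dots,\omega_j)$ to the sum, over $0=i_0\le i_1\le\dots\le i_m=j$, of the tensor whose $b$th factor is the $b$th component of $(\omega_{i_{b-1}},\dots,\omega_{i_b})$. We call this \emph{splitting}. There is exactly one summand for each way of distributing the degree $j$ among the factors. When a random simplex of a product space is split, the factors of each summand are independent random simplices. Applying $\eps$ to one factor gives the splitting of the remaining components.

\medskip\noindent{\bf Polyhedral chains.}
For a real vector space $V$, let $\sP(V)$ be the complex of polyhedral chains mod $2$; see~\cite{Fleming}. A chain of degree $k$ is a finite sum of convex $k$-polytopes, up to subdivision. Its support is a finite union of such polytopes, and it vanishes if $k>\dim V$. Cartesian products and images under linear maps define morphisms, where a polytope whose dimension drops is sent to zero. Coning from the origin is a contraction.

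\medskip\noindent{\bf Resolutions.}
For $G=\Z_2^a$ with generators $g_1,\dots,g_a$, the complex $\sW_G$ has the basis $gw_{\bk}$, where $g\in G$ and $\bk\in\mathbb N^a$. The degree of $gw_\bk$ is $|\bk|:=\sum_lk_l$, and
\[
\partial w_{\bk}=\sum_{l:\,k_l>0}(1+g_l)\,w_{\bk-\mathbf e_l}.
\]
This is the standard free resolution of $\mathbb F_2$. We need two classical facts; see~\cite{Brown}.
\begin{itemize}
\item[(W1)] For every acyclic complex with a $G$-action there is an equivariant morphism from $\sW_G$ to it. Any two such morphisms differ by $\partial h+h\partial$ for some equivariant $h$.
\item[(W2)] The cohomology ring $H^*(G;\mathbb F_2)$ is a polynomial ring, so it has no zero divisors.
\end{itemize}

\noindent{\bf Boxes and slices.}
Define a morphism $\sS((0,\infty))\otimes\sI\to\sP(\R)$ by
\[
(\tau)\otimes[-1,1]\mapsto[-\tau,\tau],\qquad(\tau)\otimes\{\pm1\}\mapsto\{\pm\tau\},\qquad(\tau,\tau')\otimes\{\pm1\}\mapsto\operatorname{conv}\{\pm\tau,\pm\tau'\},
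\]
with matching signs, and by zero in higher degrees. Splitting and taking products gives a morphism
\[
\Theta:\sS\big((0,\infty)^D\big)\otimes\sI^D\to\sP(\R^D),
\]
which commutes with sign changes of coordinates. Explicitly, for a $j$-simplex $\bt$ and a face $\beta$, the chain $\Theta(\bt\otimes\beta)$ is a sum of boxes. There is one box for each partition $J_1\cup J_2$ of the fixed coordinates of $\beta$ with $|J_1|=j$, and its $i$th side is
\begin{equation}\label{eq:box}
\operatorname{conv}\{\beta_i\tau_i,\beta_i\tau_i'\}\ \text{ if }i\in J_1,\qquad\{\beta_i\tau_i\}\ \text{ if }i\in J_2,\qquad[-\tau_i,\tau_i]\ \text{ otherwise}.
\end{equation}
Here $\tau_i$ and $\tau_i'$ are the $i$th coordinates of distinct vertices of $\bt$.

For $Z\in\sP(\R^d\times\R^D)$ and a sum $Y$ of such boxes, let $Z\sqcap Y\in\sP(\R^d)$ be the projection of $Z\cap(\R^d\times Y)$ to $\R^d$. Given $Z$, the intersection is transversal for almost every $\bt$. The slice then has degree $\deg Z+\deg Y-D$, and
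\begin{equation}\label{eq:leibniz}
\partial(Z\sqcap Y)=\partial Z\sqcap Y+Z\sqcap\partial Y .
\end{equation}

The following is a chain version of the Borsuk--Ulam theorem for $\Z_2^a$; compare~\cite{FH}.

\begin{lemma}\label{lem:parity}
Let $E=\Z_2^a$ act trivially on $\R^d$, where $d\ge0$, and by a non-trivial character on each coordinate of $\R^D$. There is an $\bl\in\mathbb N^a$ with $|\bl|=D$ and the following property. If $\psi:\sW_E\to\sI^D\otimes\sP(\R^d\times\R^D)$ is an equivariant morphism and $\psi(w_{\bl})=\sum_\beta\beta\otimes Z_\beta$, then
\[
\eps\Big(\sum_\beta Z_\beta\sqcap\Theta\big((\tau)\otimes\beta\big)\Big)=1\quad\text{for almost every }\tau\in(0,\infty)^D .
\]
\end{lemma}

\begin{proof}
The left-hand side is an $E$-invariant linear function of $\psi(w_\bl)$, and it vanishes on boundaries by~\eqref{eq:leibniz}. By invariance it also vanishes on $h(\partial w_\bl)$ whenever $h$ is equivariant. Hence, by (W1), it does not depend on $\psi$. Take $\psi(w)=\psi_0(w)\otimes\{0\}$, where $\psi_0:\sW_E\to\sI^D$ is an equivariant morphism. The quantity in question is then the coefficient of $[-1,1]^D$ in $\psi_0(w_\bl)$.

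These coefficients form a cocycle on $\sW_E$. For $D=1$ its class is the given character, a non-zero element of $H^1(E;\mathbb F_2)$. In general we may take $\psi_0$ to be a diagonal $\sW_E\to\sW_E^{\otimes D}$ followed by the morphisms for the individual coordinates. The class is then the cup product of the $D$ characters, which is non-zero by (W2). So the cocycle is non-zero on some $w_\bl$.
\end{proof}

\subsection{Elementary volume estimates}

We prove both theorems together, and speak of the \emph{Spencer case} and the \emph{Koml\'os case}. In the Koml\'os case, $\|\cdot\|$ denotes $\|\cdot\|_2$ and $\vol_k$ is the usual $k$-dimensional volume in $\R^d$. In the Spencer case, $\|\cdot\|$ denotes $\|\cdot\|_\infty$. On a $k$-dimensional subspace and its translates, $\vol_k$ is then the least of the volumes induced by Euclidean norms on that subspace which dominate $\|\cdot\|_\infty$. The minimum is attained by the John ellipsoid; this is the inscribed Riemannian volume of Finsler geometry. In both cases $\vol_0$ counts points. We omit the subscript when it is the degree of the chain at hand.

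Let $E=\Z_2^a$, $q=2^a$, and $D=(q-1)d$. For $\bz=(z_g)_{g\in E}\in(\R^d)^E$, let $\bar\bz:=\frac1q\sum_gz_g$. Let $\hat\bz\in\R^D$ list the coordinates of the vectors $\frac1q\sum_g\chi(g)z_g$, as $\chi$ ranges over the non-trivial characters of $E$. We identify $(\R^d)^E$ with $\R^d\times\R^D$ through $\bz\mapsto(\bar\bz,\hat\bz)$. The action of $E$ that permutes the vectors $z_g$ is then as in Lemma~\ref{lem:parity}, and Fourier inversion gives
\begin{equation}\label{eq:close}
\|z_g-\bar\bz\|_\infty\le(q-1)\|\hat\bz\|_\infty\quad\text{for every }g\in E .
\end{equation}
The proof of the next lemma is deferred to Appendix~\ref{app}.

\begin{lemma}\label{lem:vol}
\begin{enumerate}
\item[(a)] The convex hull of $z_0,\dots,z_k\in\R^d$ has $\vol_k$ at most $\frac{b_k^k}{k!}\prod_{i=1}^k\|z_i-z_{i-1}\|$, where $b_k=\sqrt k$ in the Spencer case and $b_k=1$ in the Koml\'os case.
\item[(b)] If $B$ is a Borel subset of a $k$-polytope, then its projection to any $k$ coordinates has Lebesgue measure at most $\vol_k(B)$.
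\item[(c)] In the Spencer case let $\theta=1$ and $\kappa=q^{-1/2}$. In the Koml\'os case let $\theta\ge1$ be arbitrary and $\kappa=q^{-1}(1+q\theta^{-2})^{1/2}$. Let $(Z_g)_{g\in E}$ be polytopes in $\R^d$ whose dimensions sum to $m$, and let $\nu$ be the product of their volume measures. Then for all $J\subseteq[D]$ with $|J|\le m$, all Borel sets $B\subseteq\prod_gZ_g$, and all Borel functions $f\ge0$,
\[
\int_{\R^J}f(t)\,\vol_{m-|J|}\{\bar\bz:\bz\in B,\ \hat\bz_J=t\}\,dt\le\kappa^m\theta^{|J|}\int_Bf(\hat\bz_J)\,d\nu(\bz).
\]
\end{enumerate}
\end{lemma}

\section{Proof of the main results - Theorems~\ref{thm:main} and~\ref{thm:komlos}}

A \emph{filling} consists of a probability space $\Omega$ with a measure-preserving involution $\alpha$, and a morphism
\[
\Gamma:\sI^n\otimes\sS(\Omega)\to\sP(\R^d)
\]
that commutes with $\alpha$, where $\alpha$ acts on the cube and on $\R^d$ by negation. We only require that $\Gamma(\sigma\otimes\bo)$ be defined, and that the relevant identities hold, almost surely for a random simplex $\bo$. The chains constructed below depend semi-algebraically on finitely many real coordinates of $\bo$, so no questions of measurability arise.

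Let $F$ be a Spencer map or a Koml\'os map. By appending zero coordinates we may assume that $d$ exceeds a large absolute constant. The bounds to be proved are then smaller than $d$, so we may truncate every coordinate of $F$ to $[-d,d]$. This preserves the hypotheses. Put
\[
A_\rho:=\{z\in\R^d:\|z-F(x)\|_\infty>\rho\text{ for every }x\in\{-1,1\}^n\}.
\]
A filling has \emph{type} $(K,\rho,v,y,N)$, where $0<y\le1$, if it vanishes in all degrees exceeding $K$ and
\begin{equation}\label{eq:type}
\Ex\,\vol\big(\supp\Gamma(\sigma\otimes\bo)\cap A_\rho\big)\le N\,v^{k+j}y^{-j}
\end{equation}
holds for every $k$-face $\sigma$, every $j\ge0$, and a random $j$-simplex $\bo$. Here $v$ is the unit of length, $1/y$ is the cost of each dimension spent on varying the random choices, and $N$ is the normalised bad volume. For $\eta\ge0$ let
\[
p_\eta(\Gamma):=\max_{\sigma,j}\ \Pr\big[\supp\Gamma(\sigma\otimes\bo)\cap[-\eta,\eta]^d\ne\emptyset\big].
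\]
Only the finitely many pairs with $\dim\sigma+j\le d$ contribute. The theorems follow from two claims.

\begin{claim}\label{clm:exists}
There is a filling of type $(K,\rho,v,y,e^{-K})$ with $K\ge(15+\log(1/y))d$, where $\rho+v=O(\sqrt d)$ in the Spencer case and $\rho+v=O(\log^{7/2}d)$ in the Koml\'os case.
\end{claim}

\begin{claim}\label{clm:hit}
Every filling satisfies $p_0(\Gamma)\ge e^{-14d}$.
\end{claim}

\noindent{\bf Claims~\ref{clm:exists} and~\ref{clm:hit} imply Theorems~\ref{thm:main} and~\ref{thm:komlos}:}
Let $\Gamma$ be as in Claim~\ref{clm:exists} and suppose that $\DISC(F)>\rho+v$. Then $Q:=[-v,v]^d$ is contained in $A_\rho$. Equip $Q$ with the uniform measure and with negation.

Sending a vertex to a point, a $1$-simplex to a segment, and higher simplices to zero is a morphism $\sS([-v,v])\to\sP(\R)$. Splitting and taking products gives a morphism $\Xi:\sS(Q)\to\sP(\R^d)$. Define a filling $\Gamma^*$ over $\Omega\times Q$ by splitting, applying $\Gamma\times\Xi$, and taking the image under $(z,z')\mapsto z-z'$.

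A value of $\Gamma^*$ of degree at most $d$ has at most $2^d$ summands, indexed by sets $J\subseteq[d]$. Each is the image of $Z\times Y$, where $Z=\Gamma(\sigma\otimes\bo)$ has degree at most $d-|J|$. The box $Y\subseteq Q$ has segments as its sides in $J$, and its other sides are uniformly random points, independent of each other and of $Z$. The summand can cover the origin only if the projection of $\supp Z\cap A_\rho$ to the coordinates outside $J$ contains the point formed by these sides. This has probability zero if $\deg Z<d-|J|$. Otherwise its probability is at most $e^{-K}y^{-d}$, by Lemma~\ref{lem:vol}(b) and~\eqref{eq:type}. Hence
\[
p_0(\Gamma^*)\le2^de^{-K}y^{-d}\le2^de^{-15d}<e^{-14d},
\]
contrary to Claim~\ref{clm:hit}. \hfill$\square$

\medskip
Both claims are proved by iterating one construction, which we describe next.

\subsection{Consensus}\label{sec:consensus}

Fix a filling $\Gamma$ over $\Omega$, an integer $a\ge1$, and an absolutely continuous distribution on $(0,\tau^*]$ with distribution function $\varphi$. Let $E$, $q$, and $D$ be as above. Put $G:=E\times\langle\alpha\rangle$, with generators $g_1,\dots,g_a$ and $g_{a+1}=\alpha$. We construct a new filling $\Gamma'$ from $q$ copies of $\Gamma$, indexed by $E$.

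\medskip\noindent{\bf Dividing the coordinates among the copies.}
Let $G$ act on $[-1,1]^E$, with $E$ permuting the coordinates and $\alpha$ negating them. Define a complex $\sX$ as follows. In degree $r\ge1$ it consists of the $(r+1)$-chains of $\sI^{\otimes E}$, with their usual boundary. In degree $0$ it consists of the $1$-chains $u$ whose boundary in $\sI^{\otimes E}$ is a multiple of $\{\mathbf1\}+\{-\mathbf1\}$, and $\eps(u)$ is that multiple. Since $\sI^{\otimes E}$ is acyclic, so is $\sX$. The rules
\begin{equation}\label{eq:X}
u\otimes[-1,1]\mapsto u,\qquad u\otimes\{\pm1\}\mapsto\eps(u)\{\pm\mathbf1\}
\end{equation}
define a morphism $\sX\otimes\sI\to\sI^{\otimes E}$.

\medskip\noindent{\bf Giving the copies independent samples.}
Fix a linear order on the set of \emph{labels} $\Lambda:=E\times\mathbb N$. Let $\sT$ be the subcomplex of $\sS(\Lambda)^{\otimes E}$ spanned by the tensors $t=\bigotimes_gt_g$ of simplices in which no label occurs twice. Here $E$ permutes the tensor factors without changing the labels, and $\alpha$ acts trivially.

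Given such a $t$ and a simplex $\bc$ of $\sS(\Omega^\Lambda)$, keep the components of $\bc$ whose labels occur in $t$, and split them. In each summand $\bigotimes_\iota\bc_\iota$, substitute the list of vertices of $\bc_\iota$ for the label $\iota$ in $t$. This defines a morphism
\begin{equation}\label{eq:T}
\sT\otimes\sS(\Omega^\Lambda)\to\sS(\Omega)^{\otimes E}.
\end{equation}
Indeed, in the boundary of the result, the deletions from the simplices $\bc_\iota$ of positive degree account for $\partial\bc$, and the deletions of those of degree zero account for $\partial t$. As labels are not repeated, a random simplex $\bc$ gives rise to $q$ \emph{independent} random simplices in every summand.

Put $\sO:=\sX^{\otimes n}\otimes\sT$. Using~\eqref{eq:X} in each of the $n$ coordinates, together with~\eqref{eq:T}, we obtain a morphism
\[
\sO\otimes\sI^n\otimes\sS(\Omega^\Lambda)\to\big(\sI^n\otimes\sS(\Omega)\big)^{\otimes E},\qquad u\otimes\sigma\otimes\bc\mapsto u\cdot(\sigma\otimes\bc).
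\]
It is $G$-equivariant, where $E$ acts trivially on $\sigma$ and $\bc$.

We need a morphism from $\sW_G$ to $\sO$ with few terms. The \emph{pattern} of a pure tensor in $\sO$ is the list $\big((r_b)_{b\in[n]},(r_g)_{g\in E}\big)$ of the degrees of its $n+q$ factors.

\begin{lemma}\label{lem:terms}
There is an equivariant morphism $\mu:\sW_G\to\sO$ such that the chains $\mu(gw_\bk)$ are sums of pure tensors, called \emph{terms}, with the following properties.
\begin{enumerate}
\item[(i)] In each term, the factors in $\sS(\Lambda)$ are single simplices, and the factors of degree $0$ in $\sX$ are paths with $q$ edges.
\item[(ii)] Over all $g\in G$ and all $\bk$ together, at most $2q(2a+2)^r$ terms have any given pattern of total degree $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a path $o$ with $q$ edges from $-\mathbf1$ to $\mathbf1$, and a contraction of $\sX$ to $o$. Let $H_r$ be the contraction~\eqref{eq:contraction} of $\sX^{\otimes n}\otimes\sS(\Lambda)^{\otimes E}$ in which the $g$th simplicial factor is contracted by prepending the label $(g,r)$. Define
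\[
U_{\mathbf0}:=o^{\otimes n}\otimes\bigotimes_{g\in E}\big((g,0)\big),\qquad U_\bk:=H_{|\bk|}\sum_{l:\,k_l>0}(1+g_l)U_{\bk-\mathbf e_l}.
\]
The elements $1+g_l$ commute and have square zero. By induction, the sum on the right is therefore a cycle in $\ker\eps$, and so it equals $\partial U_\bk$. Each step introduces only new and distinct labels, whence $U_\bk\in\sO$. Set $\mu(gw_\bk):=gU_\bk$. Expand the recursion, discarding the tensors in which some $P_b$ is applied to a factor of positive degree. Property (i) is preserved at each step.

In a surviving term, the contraction was last applied to the first factor of positive degree. Thus the pattern of the term, together with the choice of $l\in[a+1]$ and of one of $1$ and $g_l$, determines the pattern of the term it came from. By induction, the chains $U_\bk$ contain at most $(2a+2)^r$ terms of each pattern in total. Since $|G|=2q$, (ii) follows.
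\end{proof}

\noindent{\bf The new filling.}
Let $\alpha$ act on $\R^D$ by negation. Choose an equivariant morphism $\psi:\sW_G\to\sI^D\otimes\sW_G$ by (W1), and let $\bl$ be as in Lemma~\ref{lem:parity}. For a simplex $\bs=(s_0,\dots,s_j)$ of $\sS(\{-1,1\})$ with alternating signs, put
\[
\Psi(\bs):=(1\otimes\mu)\,\psi\big(\alpha^{(1-s_0)/2}w_{(\bl,j)}\big)\in\sI^D\otimes\sO,
\]
and put $\Psi(\bs):=0$ if the signs do not alternate. An alternating simplex of positive degree has exactly two alternating facets, which begin with opposite signs. The alternating facets of any other simplex cancel. Consequently,
\begin{equation}\label{eq:Psi}
\partial\Psi(\bs)+\Psi(\partial\bs)\in\sum_{l=1}^a(1+g_l)\big(\sI^D\otimes\sO\big),\qquad\Psi(-\bs)=\alpha\Psi(\bs).
\end{equation}

Let $\Omega':=\{-1,1\}\times\Omega^\Lambda\times(0,\tau^*]^D$ with the product measure, where the sign is uniform and the last $D$ coordinates, the \emph{thresholds}, have distribution function $\varphi$. The involution reverses the sign, acts on each copy of $\Omega$, and fixes the thresholds. To define $\Gamma'(\sigma\otimes\bo')$, split $\bo'$ into summands $\bs\otimes\bc\otimes\bt$, expand $\Psi(\bs)$ into summands $\beta\otimes u$, and add up the chains
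\begin{equation}\label{eq:def}
\Gamma^{\times E}\big(u\cdot(\sigma\otimes\bc)\big)\sqcap\Theta(\bt\otimes\beta).
\end{equation}
Here $\Gamma^{\times E}$ applies $\Gamma$ to each of the $q$ factors and takes the Cartesian product in $(\R^d)^E=\R^d\times\R^D$.

\begin{lemma}
$\Gamma'$ is a filling.
\end{lemma}

\begin{proof}
In~\eqref{eq:def}, $\Gamma$ is evaluated only at random simplices, and these are independent of $\bt$. Hence its defining identities and~\eqref{eq:leibniz} apply almost surely. The map $\Psi$ raises degrees by $D$ and slicing lowers them by $D$, so $\Gamma'$ preserves degrees.

The expression~\eqref{eq:def} is multilinear in $\beta,u,\sigma,\bc,\bt$. By~\eqref{eq:leibniz}, its boundary is the sum of the five expressions obtained by applying $\partial$ to one argument. Replacing $\beta\otimes u$ by $g\beta\otimes gu$ with $g\in E$ moves the intersection by $g$, which does not change its projection to $\R^d$. Thus the error in~\eqref{eq:Psi} contributes zero, and $\Gamma'$ commutes with $\partial$. It commutes with $\alpha$ because all its ingredients do.

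Finally, let $\sigma$ and $\bo'=(s,\bc,\tau)$ be vertices; by symmetry we may take $s=1$. Include $\sW_E$ in $\sW_G$ by $w_\bk\mapsto w_{(\bk,0)}$, apply $(1\otimes\mu)\psi$, and then apply $u\mapsto\Gamma^{\times E}(u\cdot(\sigma\otimes\bc))$ to the second factor. The result is an $E$-equivariant morphism $\sW_E\to\sI^D\otimes\sP(\R^d\times\R^D)$ that does not depend on $\tau$. Lemma~\ref{lem:parity} now gives $\eps(\Gamma'(\sigma\otimes\bo'))=1$ almost surely.
\end{proof}

\noindent{\bf The summands.}
Fix a $k$-face $\sigma$ and let $\bo'$ be a random $j$-simplex. Fully expanded, $\Gamma'(\sigma\otimes\bo')$ is a sum of chains
\begin{equation}\label{eq:summand}
\Big(\prod_{g\in E}Z_g\Big)\sqcap Y,\qquad Z_g=\Gamma(\sigma_g\otimes\bo_g),
\end{equation}
where $Y\subseteq[-\tau^*,\tau^*]^D$ is a box as in~\eqref{eq:box}. A summand is specified by four choices.
\begin{itemize}
\item[(S1)] A term $u$ from Lemma~\ref{lem:terms}, say of pattern $((r_b),(r_g))$ and total degree $r$. By~\eqref{eq:X}, $r_b=0$ for every fixed coordinate $b$ of $\sigma$.
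\item[(S2)] For every free coordinate $b$ of $\sigma$, a face of $[-1,1]^E$ occurring in the $b$th factor of $u$. There are $q$ options if $r_b=0$, and at most $3^q$ otherwise.
\item[(S3)] The degrees of the simplices $\bc_\iota$ for the labels $\iota$ occurring in $u$; let $j^*$ be their sum. Copy $g$ has $r_g+1$ labels, so there are $\binom{j_g}{r_g}$ ways for $\bo_g$ to have degree $j_g$.
\item[(S4)] Disjoint sets $J_1,J_2\subseteq[D]$ with $|J_1|+|J_2|\le r$, and the signs $\beta_i$ for $i\in J_1\cup J_2$.
\end{itemize}
Indeed, $\bt$ must have degree $|J_1|$ and $\bs$ must have degree $r-|J_1|-|J_2|$, so these choices determine the summand in the splitting of $\bo'$. Each basis element of $\sI^D\otimes\sW_G$ occurs at most once in a value of $\psi$, so no list of choices occurs twice. Comparing degrees gives
\begin{equation}\label{eq:degrees}
j=r+j^*-|J_2|,\qquad m:=\sum_g\deg Z_g=k+r+j^*=k+j+|J_2| .
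\end{equation}
For given choices, the faces $\sigma_g$ are deterministic, and the $\bo_g$ are random simplices independent of each other and of $Y$. Whether a given list occurs depends on the random signs; in upper bounds we include all lists.

\subsection{Every filling covers the origin}

\begin{proof}[Proof of Claim~\ref{clm:hit}]
We first show that there is an $M=M(n,d)$ such that
\begin{equation}\label{eq:weak}
p_\eta(\Gamma)\ge1/M\quad\text{for every filling $\Gamma$ and every $\eta>0$}.
\end{equation}
Let $\mathsf C$ be the subcomplex of $\sS(\{-1,1\}\times\mathbb N)$ spanned by the simplices with strictly increasing second coordinates, where $\alpha$ reverses the first coordinates. It is acyclic, since every chain can be coned off by appending a vertex. Fix an equivariant morphism $\sW_{\langle\alpha\rangle}\to\sI^d\otimes\sI^n\otimes\mathsf C$, and let $M$ be the number of basis elements in the image of $w_d$.

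Take independent samples $\xi_0,\xi_1,\dots$ from $\Omega$, and substitute $\xi_i$ for $(1,i)$ and $\alpha\xi_i$ for $(-1,i)$. This turns every simplex of $\mathsf C$ into a random simplex. Applying $\Gamma$, we almost surely obtain an equivariant morphism $\sW_{\langle\alpha\rangle}\to\sI^d\otimes\sP(\R^d)$. Apply Lemma~\ref{lem:parity} to the group $\langle\alpha\rangle$ acting on $\R^0\times\R^d$, with $\tau\in(0,\eta)^d$. It shows that one of the $M$ chains meets $[-\eta,\eta]^d$, and~\eqref{eq:weak} follows.

Next, let $\Gamma'$ be obtained from $\Gamma$ by consensus with $a=1$ and $\tau^*=\eta/2$, so that $q=2$ and $D=d$. We count the summands when $k+j\le d$.
\begin{itemize}
\item By~\eqref{eq:degrees}, $r+j^*\le j+d$. There are at most $2^{k+j+d+2}\le2^{2d+2}$ patterns, and at most $4\cdot4^{j+d}$ terms of each.
\item As $\sX$ now comes from a square, (S2) offers two options when $r_b=0$ and at most one otherwise. This gives at most $2^k$ choices.
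\item In (S3) we assign degrees with sum at most $j+d-r$ to $r+2$ labels, in at most $2^{j+d+2}$ ways.
\item There are at most $5^d$ choices in (S4).
\end{itemize}
The total is at most $64\cdot(4\cdot16\cdot4\cdot5)^d\le e^{14d}$. If the summand~\eqref{eq:summand} meets $[-\eta/2,\eta/2]^d$, then by~\eqref{eq:close} both of the independent chains $Z_g$ meet $[-\eta,\eta]^d$. Therefore
\begin{equation}\label{eq:square}
e^{14d}p_{\eta/2}(\Gamma')\le\big(e^{14d}p_\eta(\Gamma)\big)^2 .
\end{equation}

Suppose that $p_0(\Gamma)<e^{-14d}$. Supports are compact, so $p_\eta(\Gamma)<e^{-14d}$ for some $\eta>0$. Iterating~\eqref{eq:square} produces a filling that violates~\eqref{eq:weak}.
\end{proof}

\subsection{A filling close to the values of \texorpdfstring{$F$}{F}}

From here on, $a=10$ and $q=1024$. Put $K_0:=\lceil\log d\rceil$ and $v_0:=e^5b_{K_0}$, with $b_k$ as in Lemma~\ref{lem:vol}(a). The first lemma below starts the iteration and the second describes one round.

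\begin{lemma}\label{lem:base}
For every $y\in(0,1]$ there is a filling of type $(K_0,K_0,v_0,y,e^{-2K_0})$.
\end{lemma}

\begin{lemma}\label{lem:round}
Let $\kappa$ and $\theta$ be as in Lemma~\ref{lem:vol}(c). If there is a filling of type $(K,\rho,v,y,N)$ and $0<y'\le\min\{1,2y\}$, then there is a filling of type $(K',\rho',v',y',N')$, where $K'=qK$, $v'=q\kappa v$,
\[
\rho'=\rho+\frac{q\theta v'}{y'}\log\Big(1+\frac{qd}{y'K'}\Big),\qquad\text{and}\qquad N'=\exp\big(4^q(1+y'K')\big)N^q .
\]
\end{lemma}

Before proving these lemmas, we deduce the remaining claim from them.

\begin{proof}[Proof of Claim~\ref{clm:exists}]
Let $c:=4^{-q-1}$ and $K_t:=q^tK_0$. We apply Lemma~\ref{lem:base} and then $T$ rounds of Lemma~\ref{lem:round}, obtaining types $(K_t,\rho_t,v_t,y_t,N_t)$. The parameters chosen below satisfy $y_t\le2y_{t-1}$ and $\sum_{t=1}^Ty_t\le2c$. As $d$ is large, $K_0\ge4^q$. Hence
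\[
\frac{\log N_T}{K_T}=-2+4^q\sum_{t=1}^T\Big(\frac1{K_t}+y_t\Big)\le-1,
\]
that is, $N_T\le e^{-K_T}$.

In the Spencer case, let $T$ be least such that $K_T\ge(15+\log(1/c))d$, and put $y_t:=c2^{t-T}$. Then $K_T=\Theta(d)$ and $v_t=e^5\sqrt{K_t}$. Since $\sqrt q=32$, round $T-i$ increases $\rho$ by $O\big(\sqrt d\,(i+1)16^{-i}\big)$. Thus $\rho_T+v_T=O(\sqrt d)$.

In the Koml\'os case, let $T$ be least such that $K_T\ge d^2$, and put $y_t:=c/T$ and $\theta:=\sqrt{qT}$. Then $T=O(\log d)$, so $K_T\ge(15+\log(1/y_T))d$. Moreover $v_t=e^5(1+1/T)^{t/2}\le e^6$. Each round increases $\rho$ by $O(T^{3/2}\log d)$, whence $\rho_T+v_T=O(\log^{7/2}d)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Triangulate each $k$-face of the cube by the $k!$ simplices spanned by the monotone edge paths from its least to its greatest vertex. These triangulations are compatible and invariant under negation. Extend $F$ affinely over each simplex. Let $\Gamma(\sigma)$ be the image chain of $\sigma$ if $\dim\sigma<K_0$, the cone from the origin over $\Gamma(\partial\sigma)$ if $\dim\sigma=K_0$, and zero if $\dim\sigma>K_0$. Since coning is a contraction and $\partial^2=0$, this is a morphism, and it commutes with $\alpha$. Let $\Omega$ be a point, and set $\Gamma(\sigma\otimes\bo):=\eps(\bo)\Gamma(\sigma)$.

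If $\dim\sigma<K_0$, then $\Gamma(\sigma)$ lies within $\ell_\infty$-distance $K_0$ of $F(x)$ for any vertex $x$ of $\sigma$, so it misses $A_{K_0}$. If $\dim\sigma=K_0$, then $\Gamma(\sigma)$ is a sum of $2K_0\cdot(K_0-1)!$ simplices. Each has vertices $0,F(x_1),\dots,F(x_{K_0})$, where $x_1,\dots,x_{K_0}$ is an edge path and $\|F(x_1)\|\le d^2$. By Lemma~\ref{lem:vol}(a), the total volume is at most $2d^2b_{K_0}^{K_0}\le e^{-2K_0}v_0^{K_0}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Set $s:=\theta v'/y'$, $\delta:=y'K'/(qd)$, and $\tau^*:=s\log(1+1/\delta)$. Apply consensus with
\[
\varphi(t):=\min\{1,\ \delta(e^{t/s}-1)\},\qquad t\ge0 .
\]
The density satisfies $s\varphi'\le\varphi+\delta$, and $\rho'=\rho+q\tau^*$. In a non-zero summand every $Z_g$ has degree at most $K$, so $k+j\le m\le K'$ by~\eqref{eq:degrees}. Thus $\Gamma'$ vanishes in degrees exceeding $K'$. It remains to show, for a $k$-face $\sigma$ with $k\le K'$, that
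\[
R:=(y')^j(v')^{-k-j}\,\Ex\,\vol\big(\supp\Gamma'(\sigma\otimes\bo')\cap A_{\rho'}\big)\le N' .
\]
We bound $R$ by adding the contributions of the summands~\eqref{eq:summand}.

\medskip\noindent{\bf Averaging over the thresholds.}
Fix the choices (S1)--(S3). These determine the joint distribution of the chains $Z_g$, so in computing expectations we may use the same random chains $Z_g$ for all choices in (S4). Condition on them. Let $B:=\prod_g(\supp Z_g\cap A_\rho)$, with product volume $\nu$. By~\eqref{eq:close}, the part of the summand lying in $A_{\rho'}$ is contained in $\{\bar\bz:\bz\in B,\ \hat\bz\in Y\}$.

For $\bz\in B$ write $\varphi_i:=\varphi(|\hat\bz_i|)$ and $\varphi_i':=\varphi'(|\hat\bz_i|)$. The sides~\eqref{eq:box} of $Y$ are independent. For $i\notin J_1\cup J_2$, the $i$th side contains $\hat\bz_i$ with probability $1-\varphi_i$. For $i\in J_1$ this probability, summed over the two signs $\beta_i$, is at most $2\varphi_i$. Integrate first over the sides in $J_2$, using Lemma~\ref{lem:vol}(c), and then over the others. For fixed $J_1$ and $J_2$, the expected volume, summed over all signs, is at most
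\[
\kappa^m\theta^{|J_2|}\int_B\ \prod_{i\in J_1}2\varphi_i\prod_{i\in J_2}\varphi_i'\prod_{i\notin J_1\cup J_2}(1-\varphi_i)\,d\nu .
\]
By~\eqref{eq:degrees} and the definitions of $v'$ and $s$,
\[
(y')^j(v')^{-k-j}\kappa^m\theta^{|J_2|}=(y')^{r+j^*}(qv)^{-m}s^{|J_2|}.
\]
Moreover, at every point of $B$,
\[
\sum_{|J_1|+|J_2|\le r}\ \prod_{i\in J_1}2\varphi_i\prod_{i\in J_2}s\varphi_i'\prod_{i\notin J_1\cup J_2}(1-\varphi_i)
\le3^r\prod_{i=1}^D\Big(1-\varphi_i+\frac{2\varphi_i+\varphi_i+\delta}3\Big)\le3^re^{y'K'} .
\]
So all the choices in (S4) together contribute at most $e^{y'K'}3^r(y')^{r+j^*}(qv)^{-m}\nu(B)$.

\medskip\noindent{\bf Averaging over the copies.}
The chains $Z_g$ are independent, so~\eqref{eq:type} gives $\Ex\,\nu(B)\le N^qv^m\prod_gy^{-j_g}$. Since $m=k+r+j^*$, we obtain
\begin{equation}\label{eq:R}
R\le e^{y'K'}N^q\sum_{\text{(S1)--(S3)}}q^{-k}\Big(\frac{3y'}q\Big)^r\Big(\frac{y'}q\Big)^{j^*}\prod_{g\in E}y^{-j_g}.
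\end{equation}

\medskip\noindent{\bf Summing over the terms.}
By Lemma~\ref{lem:terms} there are at most $2q\cdot22^r$ terms of each pattern. Put $\lambda:=66y'/q$. The counts in (S2) and (S3) show that the sum in~\eqref{eq:R} is at most
\[
2q\Big(1+\frac{3^q}q\sum_{i\ge1}\lambda^i\Big)^k\Bigg(\sum_{l\ge0}y^{-l}\sum_{i=0}^l\binom li\lambda^i\Big(\frac{y'}q\Big)^{l-i}\Bigg)^q .
\]
The first bracket is at most $1+3^qy'$. The second is a geometric series with ratio $67y'/(qy)\le1/2$; this is where a large $q$ is needed. As $k\le K'$, it follows that
\[
R\le2q\,2^q\exp\big((1+3^q)y'K'\big)N^q\le N' . \qedhere
\]
\end{proof}

\section{Concluding remarks}

Oddness and bounded differences alone guarantee discrepancy $O(\sqrt d)$, and under the Euclidean normalisation they guarantee discrepancy $O(\log^{7/2}d)$. We have not optimised the exponent $7/2$. A constant bound would need a further idea, because for Koml\'os maps the tolerances of the $\Theta(\log d)$ rounds do not decay. The iterated partial colouring method meets the same obstacle for matrices, and the proofs in~\cite{GFL,KL} avoid it by using convexity in a way that has no evident nonlinear counterpart.

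\begin{question}\label{que}
Is there an absolute constant $C$ such that every Koml\'os map $F:\{-1,1\}^n\to\R^d$ satisfies $\DISC(F)\le C$?
\end{question}

\appendix

\section{Proof of Lemma~\ref{lem:vol}}\label{app}

\noindent(a) The simplex has $1/k!$ times the volume of the parallelepiped spanned by the vectors $z_i-z_{i-1}$. We may assume that these are linearly independent and, by scaling, of norm one. In the Koml\'os case apply Hadamard's inequality. In the Spencer case, the Euclidean norm that gives $\sum_it_i(z_i-z_{i-1})$ the length $\sqrt k\|t\|_2$ dominates $\|\cdot\|_\infty$, and it gives the parallelepiped the volume $k^{k/2}$.

\medskip\noindent(b) In both cases $\vol_k$ is induced by a Euclidean norm for which every coordinate function is $1$-Lipschitz. By Hadamard's inequality, the projection has Jacobian at most one.

\medskip\noindent(c) It suffices to find a Euclidean norm $|\cdot|$ on the direction space of $\prod_gZ_g$ with three properties:
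\begin{itemize}
\item its volume measure is at most $\kappa^m\nu$;
\item $|\hat\bz_i|\le\theta|\bz|$ for every $i\in[D]$;
\item $\|\bar\bz\|\le|\bz|$.
\end{itemize}
Indeed, by the third property and the definition of $\vol$, the map $\bz\mapsto\bar\bz$ does not increase volume on any affine subspace. By the second property and Hadamard's inequality, the Jacobian of $\bz\mapsto\hat\bz_J$ is at most $\theta^{|J|}$. The coarea formula and the first property then give the assertion.

In the Spencer case, let $|\cdot|_g$ be the Euclidean norm defining the volume on $Z_g$, and put $|\bz|^2:=\frac1q\sum_g|z_g|_g^2$. Its volume measure is $q^{-m/2}\nu$. Every coordinate of $\bar\bz$ and of $\hat\bz$ has absolute value at most $\frac1q\sum_g|z_g|_g\le|\bz|$.

In the Koml\'os case, put $|\bz|^2:=\|\bar\bz\|_2^2+\theta^{-2}\|\hat\bz\|_2^2$. The last two properties are immediate. If $z_g$ is the only non-zero component of $\bz$, then
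\[
|\bz|=q^{-1}\big(1+(q-1)\theta^{-2}\big)^{1/2}\|z_g\|_2\le\kappa\|z_g\|_2 .
\]
The first property follows by applying Hadamard's inequality to a union of orthonormal bases of the direction spaces of the $Z_g$. \hfill$\square$

\end{document}
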